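\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\pd}{\partial}
\newcommand{\vol}{{\rm vol}}
\newcommand{\scal}{{\rm scal}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\es}{\eta_{\rm sig}}
\newcommand{\ed}{\eta_{\rm Dir}}
\newcommand{\Uu}{{\mathcal U}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Bb}{{\mathcal B}}
\newcommand{\gs}{{\mathsf g}}
\newcommand{\rs}{{\mathsf r}}
\newcommand{\ms}{{\mathsf m}}
\newcommand{\ps}{{\mathsf p}}
\newcommand{\Rs}{{\mathsf R}}
\newcommand{\Ss}{{\mathsf S}}

\numberwithin{equation}{section}

\begin{document}

\title{$\eta$ Forms and Lower Curvature Bounds}
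\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

We show that a lower curvature bound does not control the $\eta$-invariant, even without collapse, and we find the optimal power of the upper curvature bound that does.

The power can already be read off from a small calculation.

\subsubsection{Example: a circle of small surfaces}\label{example}

Let $(\Sigma,\gamma)$ be a closed oriented surface with Gauss curvature $K$. Let $\theta$ be a 1-form on $\Sigma$, and write $d\theta=2u\,dA$. For small $\delta>0$ give $\Sigma\times\R/\Z$ the metric
$$g_\delta=\delta^2\gamma+2\delta^{3/2}\,\theta\,dz+dz^2 .$$
Its curvature has size $\Lambda\approx\delta^{-2}$. By \eqref{aps sig} and Lemma~\ref{limit} below, the $\eta$-invariant of its signature operator is
\begin{equation}\label{ex}
\es(g_\delta)=\frac{\pm1}{6\pi^2\sqrt\delta}\left(\int_\Sigma Ku\,dA+o(1)\right).
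\end{equation}
In general this has size $\Lambda^{1/4}$. These metrics collapse and need not have a lower curvature bound. We shall see that both defects can be removed without changing the power of $\Lambda$.

\subsubsection{The determinant line in the example}

The leading term of \eqref{ex} is a constant multiple of a logarithm of the holonomy of a determinant line, that of the Dirac operators on the surfaces $\Sigma\times\{z\}$. This is an instance of the Bismut--Freed holonomy theorem \cite{BF} for Quillen's $\zeta$-connection \cite{Qu}. Over a base of higher dimension the connection form is replaced by the $\eta$ form of Bismut and Cheeger \cite{BC}. For fibres with boundary, see Scott \cite{Sc} for the curvature and Nelson \cite{Ne} for the holonomy.

A theme of \cite{Sc}, and our starting point, is that these theorems concern the index form itself and not only its cohomology class. One would therefore like to know how much geometry is needed to control the index form and its transgression $\eta$.

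\subsubsection{Cheeger and Gromov on the size of $\eta$}

The basic estimate is $|\eta|\le C\,\vol(X)$ for a closed manifold $X$ of bounded geometry. It was proved by Cheeger and Gromov \cite{CG} for the signature operator and by Ramachandran \cite{Ra} for Dirac operators. Suppose that $\dim X=n$, that $-1\le\sec\le\Lambda$ with $\Lambda\ge1$, and that unit balls have volume at least $v$. After rescaling, the estimate reads
\begin{equation}\label{cg}
|\eta|\le C(n,v)\,\Lambda^{n/2}\,\vol(X).
\end{equation}

\subsubsection{Petrunin on one-sided bounds}

There are reasons to hope that $\Lambda$ could be dropped from \eqref{cg}. Petrunin \cite{Pe} proved that a lower bound on sectional curvature bounds the curvature tensor $R$ locally in $L^1$. Lebedeva and Petrunin \cite{LP} proved that $R$ converges weakly along non-collapsing sequences with such a bound. Moreover, the eigenvalues of the square of the signature operator depend continuously on the metric in the $C^0$ topology \cite{Do}.

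Dimensional analysis suggests a different answer. It compares $\eta$ with $\int_X|R|^{n/2}$, and Petrunin's theorem bounds this by $C\Lambda^{(n-2)/2}\vol(X)$.

\subsubsection{The optimal inequality}

The true exponent is half of the one given by dimensional analysis. Write $\es$ for the $\eta$-invariant of the odd signature operator and, on a spin manifold, $\ed$ for that of the Dirac operator.

\begin{thm}\label{upper}
Let $(X,g)$ be a closed oriented Riemannian manifold of dimension $n=4k-1$. Suppose that unit balls have volume at least $v>0$, and that $\sec\le\Lambda$ with $\Lambda\ge1$. Assume either that $n=3$ and $\sec\ge-1$, or that the curvature operator is non-negative. Then
\begin{equation}\label{main}
|\es(g)|\ \le\ C(n,v)\,\Lambda^{\frac{n-2}{4}}\,\vol(X).
\end{equation}
If $X$ is spin, the same bound holds for $\ed(g)$.
\end{thm}

The exponent is attained near every metric on every such manifold. To say this precisely, regard $R(g)$ as a quadratic form on $\wedge^2TX$, and let $I_g$ be the curvature tensor of constant curvature one. Put
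$$\Uu_\e(g)=\{\,g'\ :\ |g'-g|_g<\e\ \text{ and }\ R(g')>R(g)-\e I_g\ \text{ everywhere}\,\}.$$
If $g$ satisfies a strict lower bound on its curvature operator, or on its sectional, Ricci or scalar curvature, then for small $\e$ so does every metric in $\Uu_\e(g)$.

\begin{thm}\label{lower}
Let $(X,g)$ be any closed oriented Riemannian manifold of dimension $n=4k-1$, and let $\e>0$. Then $\es$ takes every real value on $\Uu_\e(g)$. Moreover, there is $c>0$ such that for all large $\Lambda$ there are $g_\pm\in\Uu_\e(g)$ with
$$|\sec(g_\pm)|\le\Lambda,\qquad \pm\,\es(g_\pm)\ \ge\ c\,\Lambda^{\frac{n-2}{4}} .$$
The same holds for $\ed$ if $X$ is spin and $g$ has positive scalar curvature.
\end{thm}

\subsubsection{The index form}

The index form is just as free, in every dimension. Its values on $\Uu_\e(g)$ are weakly dense in its cohomology class.

\begin{thm}\label{forms}
Let $(X,g)$ be a closed oriented Riemannian manifold of dimension $n\ge4j$, where $j\ge1$, and let $\Phi$ be $\wh A_j$ or $L_j$. Let $\omega$ be any closed $4j$-form cohomologous to $\Phi(g)$. For every $\e>0$ and all $(n-4j)$-forms $\psi_1,\dots,\psi_l$ there is $g'\in\Uu_\e(g)$ with
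$$\int_X\Phi(g')\wedge\psi_i=\int_X\omega\wedge\psi_i,\qquad i=1,\dots,l.$$
\end{thm}

\subsubsection{Example: spheres}

Every real number is the $\eta$-invariant of a metric on $S^{4k-1}$ which has curvature operator greater than $1$ and is as close as one likes to the unit round metric in the $C^0$ sense. So $\eta$ has no continuous extension to non-collapsed Alexandrov limits, even modulo $\Z$. On $S^4$, such metrics have a positive Euler form of total mass $2$, but their Pontryagin forms are not even weakly bounded. Thus the convergence theorem of \cite{LP} does not pass to index forms.

\subsubsection{Method and scope}

For Theorems~\ref{lower} and \ref{forms} we bend the metric convexly along an edge of codimension two. After a parabolic rescaling, a neighbourhood of the edge becomes an adiabatic family of surfaces, as in \S\ref{example}. Each of roughly $\Lambda^{(n-2)/4}$ cells along the edge then contributes the integral of an $\eta$ form. The integral in \eqref{ex} is familiar from the Kaluza--Klein reduction of the Chern--Simons action \cite{GIJP}.

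For Theorem~\ref{upper} we run the Ricci flow. The variation of $\eta$ is bounded pointwise in terms of the square root of the Euler form of Hamilton's Harnack quadratic \cite{Ha}. The integral of that Euler form, weighted by $\sqrt t$, is a time derivative. To allow negative curvature we prove a Harnack inequality for non-collapsed flows whose curvature operator is merely bounded below (Theorem~\ref{harnack}). Its proof combines Hamilton's computation with a device of Bamler, Cabezas-Rivas and Wilking \cite{BCW}.

Several other ideas are borrowed. The view of the Harnack quadratic as a space-time curvature is due to Chow and Chu \cite{CC}. It is classical that the Euler form of a non-negative curvature operator is a sum of squares, and we use the double form notation of \cite{Ku}. The monotonicity in \S\ref{euler} was suggested by the heat-flow method of Bennett, Carbery and Tao \cite{BCT}.

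For $n\ge7$ we do not prove \eqref{main} under a negative lower bound, or under a bound on sectional curvature alone. Theorems~\ref{lower} and \ref{forms} have no such restriction.

\section{Transgression Forms}

In an orthonormal frame $R_{1212}$ is a sectional curvature, $R_{ab}=R_{acbc}$ is the Ricci tensor, and $I_{abcd}=g_{ac}g_{bd}-g_{ad}g_{bc}$. Repeated indices are summed. Inequalities between tensors of curvature type refer to quadratic forms on $\wedge^2TX$.

Let $\Phi$ be a real polynomial in the Pontryagin forms, homogeneous of degree $4j$. We regard it as an invariant symmetric $2j$-linear form on $\mathfrak{gl}_n(\R)$, and we write $c_\Phi$ for the coefficient of $p_1^j$ in $\Phi$. For $L_j$ and $\wh A_j$ this is the coefficient of $x^{2j}$ in $x/\tanh x$ and in $(x/2)/\sinh(x/2)$, respectively. In both cases $c_\Phi\neq0$.

Given connections $\nabla^0,\nabla^1$ on $TX$, let $\Omega_s$ be the curvature of $(1-s)\nabla^0+s\nabla^1$, and put
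$$\wt\Phi(\nabla^0,\nabla^1)=2j\int_0^1\Phi(\nabla^1-\nabla^0,\Omega_s,\dots,\Omega_s)\,ds .$$
Then $d\wt\Phi=\Phi(\nabla^1)-\Phi(\nabla^0)$. Modulo exact forms, $\wt\Phi$ is the integral over $[0,1]$ of $\Phi(\nabla)$, for any connection $\nabla$ over $[0,1]\times X$ which restricts to $\nabla^0$ and $\nabla^1$ at the two ends.

For two metrics and a closed $(n-4j+1)$-form $\alpha$ we use the Levi-Civita connections and set
$$T_\Phi(g_0,g_1;\alpha)=\int_X\wt\Phi(g_0,g_1)\wedge\alpha .$$
It follows that $T_\Phi(g_0,g_2;\alpha)=T_\Phi(g_0,g_1;\alpha)+T_\Phi(g_1,g_2;\alpha)$.

When $n=4k-1$, the Atiyah--Patodi--Singer theorem \cite{APS} on $[0,1]\times X$ gives, with suitable sign conventions,
\begin{align}
\es(g_1)-\es(g_0)&=T_{L_k}(g_0,g_1;1),\label{aps sig}\\
\ed(g_1)-\ed(g_0)&\equiv2\,T_{\wh A_k}(g_0,g_1;1)\mod\Z.\label{aps dir}
\end{align}
The congruence \eqref{aps dir} is an equality if $g_0$ and $g_1$ are joined by a path of metrics of positive scalar curvature.

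\section{Metrics with an Edge}

Fix a closed oriented $(X^n,g)$ and a polynomial $\Phi$ of degree $4j$ with $c_\Phi\ne0$. Put $d=4j-1$ and $m=n-2$, and assume $3\le d\le n$. Both Theorem~\ref{lower} and Theorem~\ref{forms} come from the following local statement.

\begin{prop}\label{local}
Let $\e>0$, let $O\subset X$ be open, and let $\alpha^0$ be a closed $(n-d)$-form which is not identically zero on $O$. There are a linear functional $\lambda$ on closed $(n-d)$-forms with $\lambda(\alpha^0)\neq0$, and metrics $g_{\delta,s}$, defined for small $\delta>0$ and smooth in $s\in[-1,1]$, with the following properties.
\begin{enumerate}
\item[{\rm(i)}] $g_{\delta,s}$ is joined to $g$ by a path of metrics in $\Uu_\e(g)$ which equal $g$ outside a compact subset of $O$.
\item[{\rm(ii)}] $|R(g_{\delta,s})|\le C\delta^{-2}$.
\item[{\rm(iii)}] For every closed $(n-d)$-form $\alpha$, uniformly in $s$,
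$$\lim_{\delta\to0}\ \delta^{(d-2)/2}\,T_\Phi(g,g_{\delta,s};\alpha)=s^{2j-1}\lambda(\alpha).$$
\end{enumerate}
\end{prop}

The proof occupies \S\S\ref{graphs}--\ref{assembly}. Constants in this section do not depend on $\delta$ or $s$.

\subsection{Convex graphs}\label{graphs}

Choose $x\in O$ with $\alpha^0_x\ne0$. Since $n-d\le m$, there is an $m$-dimensional subspace $\Pi\subset T_xX$ on which $\alpha^0$ does not vanish.

Choose a function $q$ near $x$ with $q(x)=0$, $dq_x\ne0$, $dq_x|_\Pi=0$ and positive definite Hessian. Shrink $O$ and multiply $q$ by a small positive constant. Then $\hat g=g-dq^2$ is a metric near $\overline O$, and on $\overline O$
\begin{equation}\label{hat}
\wh R:=R(\hat g)>R(g)-\e I_g,\qquad \wh\nabla^2q>0 .
\end{equation}

For a function $f$ on $O$ with Hessian $H=\wh\nabla^2f$, the Gauss equation of its graph in $(O,\hat g)\times\R$ is
\begin{equation}\label{gauss}
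R(\hat g+df^2)=\wh R+\frac{\wedge^2H}{1+|df|^2_{\hat g}},\qquad(\wedge^2H)_{abcd}=H_{ac}H_{bd}-H_{ad}H_{bc}.
\end{equation}
Note that $H\ge H'\ge0$ implies $\wedge^2H\ge\wedge^2H'\ge0$.

Put $y_1=q$, and choose a function $y_2$ with $y_2(x)=0$ and $\ker dy_1\cap\ker dy_2=\Pi$ at $x$. Shrinking $O$ again, we may assume that $y=(y_1,y_2)$ is a submersion near $\overline O$. The \emph{edge} is the submanifold $E=\{y=0\}$. Let $\zeta\in C_c^\infty(O)$ satisfy $0\le\zeta\le1$ and equal $1$ near $x$. For $0<\delta\le1$ set
$$\rho=(|y|^2+\delta^2)^{1/2},\qquad f_\delta=q+\e_1\zeta\rho,\qquad g_\delta=\hat g+df_\delta^2 ,$$
and extend $g_\delta$ by $g$ outside $O$.

We have $\wh\nabla^2(\zeta\rho)=\zeta\,\rho_{il}\,dy_i\,dy_l+O(1)$, where $(\rho_{il})>0$ is the Hessian of $\rho$ in the variable $y$. So we may fix $\e_1>0$ so small that $|g_\delta-g|_g<\e/2$ and
\begin{equation}\label{hessian}
H=\wh\nabla^2f_\delta\ \ge\ c\,\hat g+\e_1\zeta\,\rho_{il}\,dy_i\,dy_l
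\end{equation}
for some $c>0$, and so that the same holds with $\e_1$ replaced by $\sigma\e_1$ for $0\le\sigma\le1$. By \eqref{hat} and \eqref{gauss}, varying $\sigma$ joins $g$ to $g_\delta$ inside $\Uu_\e(g)$. Also $|H|\le C/\delta$, so $|R(g_\delta)|\le C\delta^{-2}$.

This first step contributes very little to the transgression.

\begin{lem}\label{log}
$T_\Phi(g,g_\delta;\alpha)=O(1+|\log\delta|)$.
\end{lem}

\begin{proof}
Let $f=q+\sigma\e_1\zeta\rho$, regarded as a function on $[0,1]\times O$. Give $TO\oplus\R$ the connection $\wh\nabla\oplus d$, pulled back to $[0,1]\times O$. Let $\nu$ be the unit section in the direction $(-\wh\nabla f,1)$.

Projection to the first summand identifies $\nu^\perp$ with $TO$. The connection induced on $\nu^\perp$ restricts on each slice to the Levi-Civita connection of $\hat g+df^2$. Outside the support of $\zeta$ it is pulled back from that of $g$. It may therefore be used to compute $T_\Phi(g,g_\delta;\alpha)$.

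Its curvature is the compression of the curvature of $\wh\nabla$ plus a term quadratic in $\nabla\nu$. The entries of $\nabla\nu$ are 1-forms of the shape
$$O(1)+O(\rho^{-1})\,dy_1+O(\rho^{-1})\,dy_2 .$$
Each $dy_i$ occurs at most once in a non-zero wedge product. Hence the form $\Phi$ of this connection is $O(\rho^{-2})$. Finally $\int_O\rho^{-2}=O(1+|\log\delta|)$.
\end{proof}

\subsection{Adiabatic coordinates}

Fix a smooth $\hat g$-orthonormal frame of $E$ near $x$. For $w\in E$ near $x$, compose the $\hat g$-nearest point projection onto $E$ with the normal coordinates of $E$ at $w$. This defines functions $z=(z_1,\dots,z_m)$. The chart $(y,z)$ depends smoothly on $w$, and we may take it to be positively oriented. In this chart the blocks of $\hat g$ are
$$\hat g_{yy}=a_w+O(|y|+|z|),\qquad \hat g_{yz}=O(|y|),\qquad\hat g_{zz}=1+O(|y|+|z|^2),$$
where $a_w$ is a constant positive definite matrix.

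Now put
$$y=\delta Y,\qquad z=\sqrt\delta\,Z .$$
Where $\zeta=1$ we have $f_\delta=\delta\,\varphi(Y)$, with $\varphi=Y_1+\e_1(1+|Y|^2)^{1/2}$. By Taylor's theorem
\begin{equation}\label{adiabatic}
\delta^{-2}g_\delta=\delta^{-1}|dZ|^2+G_{\delta,w},
\end{equation}
where $G_{\delta,w}$ is smooth in $(\sqrt\delta,w,Y,Z)$ up to $\delta=0$. Its value there has the form
\begin{equation}\label{G0}
G_{0,w}=\gamma_w+k_{ab}(w,Y,Z)\,dZ_a\,dZ_b,\qquad\gamma_w=a_w+d\varphi^2 .
\end{equation}

The metric $\gamma_w$ on the $Y$-plane is that of the graph of a function with positive definite Hessian over a Euclidean plane. So it is complete and has Gauss curvature $K_w>0$. By the Bonnet--Myers theorem, $K_w$ is not constant.

We shall use one elementary fact about metrics of the form \eqref{adiabatic}. Let $G$ be a symmetric matrix whose block $G_{YY}$ is positive definite. Block inversion shows that $(\delta^{-1}|dZ|^2+G)^{-1}$ is smooth in $(\delta,G)$ up to $\delta=0$, and that
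\begin{equation}\label{inverse}
\lim_{\delta\to0}\,(\delta^{-1}|dZ|^2+G)^{-1}=G_{YY}^{-1}\oplus0 .
\end{equation}
The term $\delta^{-1}|dZ|^2$ has constant coefficients. It therefore enters the Christoffel symbols, and the curvature tensor with lowered indices, only through this inverse matrix.

Fix $L>0$ and let $\Bb=\{|Y|<L,\ |Z|<L\}$. We call the corresponding subset of $X$ the \emph{cell} at $w$.

\begin{lem}\label{positive}
There is $\e_2>0$, depending on $L$, with the following property. Let $h$ be a symmetric 2-tensor, compactly supported in $\Bb$, with $\|h\|_{C^2}\le\e_2$. For all small $\delta$ and all $w$ near $x$, the tensor $g'=g_\delta+\delta^2h$ is a metric on the cell at $w$, and
$$R(g')\ge\wh R,\qquad |R(g')|_{g'}\le C\delta^{-2}.$$
\end{lem}

\begin{proof}
We take components in the coordinates $(Y,Z)$. For small $\e_2$ and $\delta$, the tensor $g'$ is uniformly comparable to $\delta^2|dY|^2+\delta|dZ|^2$. By the remark following \eqref{inverse},
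\begin{equation}\label{change}
R(g')-R(g_\delta)=O(\delta^2\|h\|_{C^2}).
\end{equation}
On the cell, $\e_1\rho_{il}\,dy_i\,dy_l=\delta\,\varphi_{il}\,dY_i\,dY_l$ and $\hat g\ge c\,\delta|dZ|^2$. So \eqref{hessian} gives
$$H\ge c\,\delta\,(|dY|^2+|dZ|^2).$$
By \eqref{gauss}, $R(g_\delta)-\wh R$ is at least $c\,\delta^2$ times the Euclidean form on $\wedge^2\R^n$. For small $\e_2$ this dominates \eqref{change}, which proves the first inequality. The second follows from \eqref{change} and the bound on $R(g_\delta)$, because $g'$-unit vectors have components $O(\delta^{-1})$.
\end{proof}

\subsection{The limiting transgression form}

We choose $h$ as in \S\ref{example}. Let $\theta=\theta_i(Y)\,dY_i$ and $\beta=\beta_a(Z)\,dZ_a$ be 1-forms, and put
$$h=\theta\otimes\beta+\beta\otimes\theta .$$

\begin{lem}\label{limit}
Suppose that $G_\delta$ converges smoothly to $G_0=\gamma+k_{ab}\,dZ_a\,dZ_b$, where $\gamma$ is a metric in the variables $Y$ alone, with Gauss curvature $K$. Write $d\theta=2u\,dA_\gamma$. As $\delta\to0$, the form $\wt\Phi$ of the pair of metrics $\delta^{-1}|dZ|^2+G_\delta$ and $\delta^{-1}|dZ|^2+G_\delta+sh$ converges locally uniformly to
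\begin{equation}\label{density}
\pm\,\frac{2j\,c_\Phi}{(2\pi)^{2j}}\ s^{2j-1}\,K\,u^{2j-1}\,dA_\gamma\wedge\beta\wedge(d\beta)^{2j-2}.
\end{equation}
The sign is universal.
\end{lem}

\begin{proof}
Use $i,l,r$ for the indices of $Y$, use $a$ for those of $Z$, and use capitals for both. Put $G=G_0+sh$. By \eqref{inverse} the Christoffel symbols converge smoothly to
$$\Gamma^i_{AB}=\tfrac12\gamma^{ir}\,(\pd_AG_{Br}+\pd_BG_{Ar}-\pd_rG_{AB}),\qquad\Gamma^a_{AB}=0 .$$
So the limiting connection matrices are block triangular. One diagonal block is zero. The other is a connection $\nabla^{V,s}$ on the plane bundle $V$ spanned by the $\pd/\pd Y_i$. Invariant polynomials depend only on the diagonal blocks.

In the $Y$ directions, $\nabla^{V,s}$ is the Levi-Civita connection of $\gamma$. In the $Z$ directions its coefficients are
$$\Gamma^i_{al}=\tfrac s2\,\beta_a\,\gamma^{ir}(\pd_l\theta_r-\pd_r\theta_l).$$
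Thus $\nabla^{V,s}-\nabla^{V,0}$ is $su\beta$ times a rotation through a right angle. Both are ${\rm SO}(2)$ connections. Their Euler forms are $K\,dA/2\pi$ and $(K\,dA+db)/2\pi$, where $b=\pm su\beta$.

On a plane bundle $\Phi$ is $c_\Phi$ times the $2j$-th power of the Euler form. Since $(K\,dA)^2=0$, the limit of $\wt\Phi$ is $c_\Phi(2\pi)^{-2j}$ times
$$2j\int_0^1b\wedge(K\,dA+\sigma\,db)^{2j-1}\,d\sigma=b\wedge(db)^{2j-1}+2j\,K\,dA\wedge b\wedge(db)^{2j-2}.$$
Because $\beta\wedge\beta=0$, the terms of $db$ containing $du$ drop out. The second summand then gives \eqref{density}. The first summand is
\begin{equation}\label{horizontal}
(su)^{2j}\,\beta\wedge(d\beta)^{2j-1},
\end{equation}
which contains no $dY_i$. Its product with any $(n-d)$-form in the $dZ_a$ alone vanishes.
\end{proof}

Here and below, \eqref{density} is to be read modulo forms such as \eqref{horizontal} which contain no $dY_i$. We only ever multiply it by $(n-d)$-forms in the $dZ_a$. When $d=n$ there are no such terms.

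\begin{lem}\label{nonzero}
Let $\gamma$ be a metric on $\R^2$ whose curvature $K$ is positive and not constant. Let $\alpha\ne0$ be a constant $(n-d)$-form on $\R^m$. Then $\theta$ and $\beta$ can be chosen with compact support so that
$$\int_{\R^2}Ku^{2j-1}\,dA_\gamma\ne0,\qquad\int_{\R^m}\beta\wedge(d\beta)^{2j-2}\wedge\alpha\ne0 .$$
\end{lem}

\begin{proof}
Every $u\in C_c^\infty(\R^2)$ with $\int u\,dA_\gamma=0$ comes from a compactly supported $\theta$. Suppose the first integral vanishes for all such $u$. Taking its first variation shows that $Ku^{2j-2}$ is constant for each of them. For $j=1$ this says that $K$ is constant. For $j>1$ the constant must be zero, and then $K>0$ forces $u=0$. Both are contradictions.

Suppose the second integral vanishes for all $\beta$. Its first variation gives $(d\beta)^{2j-2}\wedge\alpha=0$ for all $\beta$. Choose a monomial $dZ_J$ which occurs in $\alpha$. There are $4j-3$ indices outside $J$. Choose $\beta$ so that $d\beta$, at the origin, is the standard symplectic form in $4j-4$ of them. Then $(d\beta)^{2j-2}\wedge\alpha\ne0$ at the origin, a contradiction.
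\end{proof}

\subsubsection{The limit as an $\eta$ form}

This paragraph is not used in the proofs. Close up the $Y$-plane, outside the support of $\theta$, to a convex surface. We obtain a family of surfaces over $\R^m$ with invertible Dirac operators, and $\nabla^{V,s}$ is the connection on its vertical tangent bundle used in \cite{BF,BC}. Adding $sh$ changes only the horizontal distribution.

For $\Phi=\wh A_j$, the fibre integral of \eqref{density} is therefore the resulting change in the degree $4j-3$ part of the $\eta$ form, up to normalization and exact forms. For $j=1$ it is the change in the $\zeta$-connection on the determinant line.

\subsection{Proof of Proposition~\ref{local}}\label{assembly}

Apply Lemma~\ref{nonzero} to $\gamma_x$ and $\alpha^0|_\Pi$. Choose $L$ so that the resulting $h$ is supported in $\Bb$. Then multiply $\theta$ by a small constant, so that $\|h\|_{C^2}\le\e_2$.

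For a form $\alpha$ on $X$, let $\alpha_w$ be its restriction to $T_wE$, regarded as a constant form in the variables $Z$. Let $\ell_w(\alpha)$ be the integral over $\Bb$ of the product of \eqref{density}, for $\gamma=\gamma_w$ and $s=1$, with $\alpha_w$. This is continuous in $w$, and $\ell_x(\alpha^0)\ne0$.

Fix a coordinate cube $E'\subset E$ about $x$, so small that $\ell_w(\alpha^0)$ has constant sign on $E'$ and $\zeta=1$ near $\overline{E'}$. Let $W_\delta$ be the set of points of $E'$ whose coordinates lie in $C_0\sqrt\delta\,\Z^m$. For a large fixed $C_0$, the cells at these points are disjoint. Define $g_{\delta,s}$ by adding $\delta^2sh$ to $g_\delta$ in each of these cells.

The tensor $\delta^2h$ has only mixed components, and $\delta^2\,dY\,dZ=\sqrt\delta\,dy\,dz$. Hence $|g_{\delta,s}-g_\delta|_g=O(\sqrt\delta)$. Properties (i) and (ii) now follow from \S\ref{graphs}, Lemma~\ref{positive} and \eqref{hat}.

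In the coordinates of the cell at $w$, the form $\delta^{-(n-d)/2}\alpha$ converges to $\alpha_w$. This convergence and that of Lemma~\ref{limit} are uniform in $w$ and $s$, because all the data are smooth in these parameters. The form $\wt\Phi(g_\delta,g_{\delta,s})$ is supported in the cells, and it is unchanged when both metrics are multiplied by $\delta^{-2}$. Therefore
$$T_\Phi(g_\delta,g_{\delta,s};\alpha)=\delta^{(n-d)/2}\sum_{w\in W_\delta}\big(s^{2j-1}\ell_w(\alpha)+o(1)\big).$$
Since $(n-d)+(d-2)=m$, multiplying by $\delta^{(d-2)/2}$ turns the right side into a Riemann sum. Its limit is $s^{2j-1}\lambda(\alpha)$, where
$$\lambda(\alpha)=C_0^{-m}\int_{E'}\ell_w(\alpha)\,dw .$$
By the choice of $E'$ we have $\lambda(\alpha^0)\ne0$. As $d\ge3$, Lemma~\ref{log} shows that $T_\Phi(g,g_\delta;\alpha)$ does not affect the limit. This proves (iii). \hfill$\Box$

\subsection{Proof of Theorems~\ref{lower} and \ref{forms}}

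For Theorem~\ref{lower} take $d=n$, $\Phi=L_k$ and $\alpha^0=1$. By \eqref{aps sig} and (iii),
$$\es(g_{\delta,s})=\delta^{-(n-2)/2}\big(s^{2k-1}\lambda(1)+o(1)\big),\qquad\lambda(1)\ne0 .$$
The left side is continuous in $s$, so it takes any given real value once $\delta$ is small. By (ii), the metrics $g_\pm$ are obtained by taking $s\in\{-1,1\}$ and $\delta$ a fixed multiple of $\Lambda^{-1/2}$.

For the Dirac operator, decrease $\e$ until all metrics in $\Uu_\e(g)$ have positive scalar curvature. By (i), \eqref{aps dir} is then an equality, and the same argument applies with $\Phi=\wh A_k$.

For Theorem~\ref{forms} write $\omega=\Phi(g)+d\xi$, and let $\Aa$ be the span of the forms $d\psi_i$. By Stokes' theorem it suffices to find $g'\in\Uu_\e(g)$ with
\begin{equation}\label{target}
T_\Phi(g,g';\alpha)=\int_X\xi\wedge\alpha\qquad\text{for all }\alpha\in\Aa .
\end{equation}

Let $r=\dim\Aa$. Evaluation on some finite subset of $X$ is injective on $\Aa$, and it remains so when the points are moved slightly. So there are disjoint open sets $O_1,\dots,O_r$ such that no non-zero element of $\Aa$ vanishes identically on any $O_i$.

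Apply Proposition~\ref{local} to $O_1,\dots,O_r$ in turn. At each step take for $\alpha^0$ a non-zero element of $\Aa$ annihilated by the functionals already found. The functionals $\lambda_1,\dots,\lambda_r$ obtained in this way restrict to a basis of $\Aa^*$.

Make all $r$ modifications at once, with the same $\delta$ and with parameters $s=(s_1,\dots,s_r)\in[-1,1]^r$. The resulting metric $g'$ lies in $\Uu_\e(g)$. In the basis $\lambda_i$, the continuous map
$$s\ \longmapsto\ \delta^{(d-2)/2}\,T_\Phi(g,g';\cdot\,)\ \in\Aa^*$$
converges uniformly to $s\mapsto(s_i^{2j-1})_i$. By the Poincar\'e--Miranda theorem its image contains $[-\frac12,\frac12]^r$ for small $\delta$. For small $\delta$ this cube also contains $\delta^{(d-2)/2}$ times the functional on the right of \eqref{target}. \hfill$\Box$

\section{A Harnack Inequality}\label{sec harnack}

In this section $(X^n,g)$ is closed, $R(g)\ge-I_g$, and unit balls have volume at least $v$. Let $g_t$, $0\le t\le\tau$, be the Ricci flow starting at $g$. The time $\tau\le1$ and all constants depend only on $n$ and $v$. The estimates that we quote are listed in the Appendix.

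Following Hamilton \cite{Ha}, put
\begin{align*}
P_{abc}&=\nabla_aR_{bc}-\nabla_bR_{ac},\\
M_{ab}&=\Delta R_{ab}-\tfrac12\nabla_a\nabla_b\,\scal+2R_{acbd}R_{cd}-R_{ac}R_{bc}+\tfrac1{2t}R_{ab}.
\end{align*}
For a 2-form $U$ and a 1-form $W$ the Harnack quadratic is
$$Q(U,W)=R_{abcd}U_{ab}U_{cd}+2P_{abc}U_{ab}W_c+M_{ab}W_aW_b .$$
We write $|U|^2=U_{ab}U_{ab}$, so that $I_{abcd}U_{ab}U_{cd}=2|U|^2$. Hamilton's theorem is that $Q\ge0$ when $R(g)\ge0$.

\begin{thm}\label{harnack}
There are $\tau,\kappa>0$, depending only on $n$ and $v$, such that for $0<t\le\tau$
$$Q(U,W)+\tfrac\kappa2\,\big(2|U|^2+t^{-5/4}|W|^2\big)\ \ge\ 0 .$$
\end{thm}

\subsection{Hamilton's identity}

Let $D_t$ be the time derivative in an evolving orthonormal frame. Any $U$ and $W$ given at one point of space-time can be extended so that, at that point,
\begin{equation}\label{extension}
\begin{gathered}
(D_t-\Delta)W=\tfrac1tW,\qquad(D_t-\Delta)U=0,\qquad\nabla W=0,\\
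\nabla_aU_{bc}=\tfrac12(R_{ab}W_c-R_{ac}W_b)+\tfrac1{4t}(g_{ab}W_c-g_{ac}W_b).
\end{gathered}
\end{equation}
By \cite[Theorem 4.1]{Ha}, which assumes nothing about the sign of the curvature, one then has at that point
\begin{equation}\label{hamilton}
(\pd_t-\Delta)Q=N(R,P,M)+\sum_{a,b}\,(P_{abc}W_c+R_{abcd}U_{cd})^2,
\end{equation}
where
\begin{align*}
N(R,P,M)={}&2R_{acbd}M_{cd}W_aW_b-2P_{acd}P_{bdc}W_aW_b\\
&+8R_{adce}P_{dbe}U_{ab}W_c+4R_{aecf}R_{bedf}U_{ab}U_{cd}.
\end{align*}

If a triple $(R,P,M)$ defines a non-negative quadratic form, then $N(R,P,M)\ge0$. Indeed, as in \cite{Ha}, write the form as $\sum_\nu(B^\nu_{ab}U_{ab}+A^\nu_aW_a)^2$ with $B^\nu$ antisymmetric. Then
$$N=\sum_{\mu,\nu}\big(B^\mu_{ac}A^\nu_cW_a-B^\nu_{ac}A^\mu_cW_a-2B^\mu_{ac}B^\nu_{bc}U_{ab}\big)^2 .$$

\subsection{A barrier}

The curvature may be as large as $C/t$, which is not integrable in time. So Hamilton's barriers do not give uniform constants. As in \cite{BCW}, we use the fact that the dangerous terms are bounded by the scalar curvature with coefficient exactly one.

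\begin{lem}\label{barrier}
Let $(\pd_t-\Delta)f=\scal\cdot f$ with $f=1$ at $t=0$. Then for $0<t\le\tau$
$$C^{-1}\le f\le C,\qquad|\nabla f|\le Ct^{-1/2}.$$
\end{lem}

\begin{proof}
The lower bound follows from $\scal\ge-C$ and the maximum principle. For the upper bound, integrate the kernel estimate \eqref{kernel} over $(X,g)$ and use the Bishop--Gromov inequality for $g$.

On the time interval $[t_0/2,t_0]$, the bounds \eqref{flow} and \eqref{shi} give
$$(\pd_t-\Delta)|\nabla f|^2\le Ct_0^{-1}|\nabla f|^2+Ct_0^{-2},\qquad(\pd_t-\Delta)f^2\le-2|\nabla f|^2+Ct_0^{-1}.$$
Apply the maximum principle to $(t-t_0/2)|\nabla f|^2+C'f^2$, with $C'$ large. This gives $t_0|\nabla f|^2\le C$ at time $t_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{harnack}}

Put $\phi=2f\exp(8t^{1/8})$ and $\psi=t^{-5/4}\phi$. By Lemma~\ref{barrier},
\begin{equation}\label{phi}
(\pd_t-\Delta)\phi=(\scal+t^{-7/8})\,\phi,\qquad\phi\le C,\qquad|\nabla\phi|\le Ct^{-1/2}\phi .
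\end{equation}
Let $R'=R+\phi I$ and $M'=M+\psi g$. The triple $(R',P,M')$ defines the form
$$Q'=Q+2\phi|U|^2+\psi|W|^2 .$$
It suffices to show that $Q'$ is positive definite for $0<t\le\tau$, after decreasing $\tau$.

The given flow is smooth up to $t=0$. So as $t\to0$ we have $R'\ge I/2$, $P=O(1)$ and $M=O(t^{-1})$, while $\psi\ge t^{-5/4}$. Hence $Q'$ is positive definite on some initial time interval, which may depend on the flow.

Suppose that $Q'$ first fails to be positive definite at a time $t\le\tau$. Then $Q'\ge0$ at that time, and $Q'(U,W)=0$ at some point for some $(U,W)\ne0$. Extend $U$ and $W$ as in \eqref{extension}. At that point
\begin{equation}\label{first}
(\pd_t-\Delta)Q'\le0 .
\end{equation}

We first compare $N(R,P,M)$ with $N(R',P,M')\ge0$. Let $R'_{ab}$ and $\scal'=\scal+n(n-1)\phi$ be the contractions of $R'$. Substituting $R=R'-\phi I$ and $M=M'-\psi g$, and using the first Bianchi identity, we get
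\begin{equation}\label{difference}
\begin{split}
N(R,P,M)={}&N(R',P,M')-2\psi\,R_{ab}W_aW_b\\
&-8\phi\,R'_{bd}U_{ab}U_{ad}+4\phi\,R'_{abcd}U_{ab}U_{cd}+4(n-2)\phi^2|U|^2\\
&-2\phi\,I_{acbd}M'_{cd}W_aW_b-8\phi\,I_{adce}P_{dbe}U_{ab}W_c .
\end{split}
\end{equation}

Since $R'\ge0$, we have
\begin{equation}\label{algebra}
2R'_{ab}W_aW_b\le\scal'\,|W|^2,\qquad4R'_{bd}U_{ab}U_{ad}\le\scal'\,|U|^2+R'_{abcd}U_{ab}U_{cd}.
\end{equation}
To see this, write $R'=\sum_\nu B^\nu\otimes B^\nu$. The differences between the right and left sides in \eqref{algebra} are then positive multiples of $\sum_\nu|B^\nu\wedge W|^2$ and $\sum_\nu|B^\nu\wedge U|^2$, respectively.

Also $R_{ab}\le R'_{ab}$. By \eqref{flow} and \eqref{shi}, $|P|\le Ct^{-3/2}$ and $|M'|\le Ct^{-2}$. Write
$${\mathcal E}=\phi\,\big(t^{-3/2}|U||W|+t^{-2}|W|^2\big).$$
Then \eqref{hamilton}, \eqref{difference} and \eqref{algebra} give
$$(\pd_t-\Delta)Q\ \ge\ -\,\scal'\,\big(2\phi|U|^2+\psi|W|^2\big)-C{\mathcal E}.$$

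Next, \eqref{extension} gives $|\nabla U|\le Ct^{-1}|W|$. Together with \eqref{phi} it yields
\begin{align*}
(\pd_t-\Delta)(2\phi|U|^2)&\ \ge\ (\scal+t^{-7/8})\,2\phi|U|^2-C{\mathcal E},\\
(\pd_t-\Delta)(\psi|W|^2)&\ =\ \Big(\scal+t^{-7/8}-\frac5{4t}+\frac2t\Big)\,\psi|W|^2 .
\end{align*}

Add the last three formulas. The terms containing $\scal$ cancel. If $\tau$ is so small that $n(n-1)\phi\le\frac12t^{-7/8}$, we obtain
$$\phi^{-1}(\pd_t-\Delta)Q'\ \ge\ t^{-7/8}|U|^2+\tfrac34\,t^{-9/4}|W|^2-Ct^{-3/2}|U||W|-Ct^{-2}|W|^2 .$$
Now $\frac94>2$ and $\frac12(\frac78+\frac94)>\frac32$. So the right side is positive if $\tau$ is small in terms of $n$ and $v$. This contradicts \eqref{first}. \hfill$\Box$

\section{The Euler Form of the Flow}\label{euler}

Let $(X,g)$ be as in Theorem~\ref{upper}, and write $n=2p+1$, so that $p=2k-1$. In dimension three, $\sec\ge-1$ is the same as $R\ge-I$. Hence \S\ref{sec harnack} applies in both cases of the theorem.

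If $R(g)\ge0$ we put $\kappa=0$. Otherwise $n=3$, and we take $\kappa$ from Theorem~\ref{harnack}. In either case
\begin{equation}\label{QE}
Q+Q_0\ge0,\qquad\text{where}\quad Q_0=\tfrac\kappa2\,\big(2|U|^2+t^{-5/4}|W|^2\big)\ge0 .
\end{equation}
We write $\vol(X)$ for the volume at time zero.

\subsection{Double forms}

Let $V$ be $TX$ with the fixed metric $g$. The equation $\pd_t\iota=\Ric\circ\iota$, with $\iota_0=1$, defines isometries $\iota_t:V\to(TX,g_t)$. We use them to pull the Levi-Civita connections back to metric connections $\nabla$ on $V$. Let $v_a$ be a local oriented orthonormal frame of $V$, let $e^a$ be the coframe dual to $\iota_tv_a$, and write $\nabla v_b=\omega_{ab}\,v_a$.

A double form is a section of $\wedge^iT^*X\otimes\wedge^lV$. Double forms are multiplied factor by factor, with no additional sign. The exterior covariant derivative $d^\nabla$ obeys the Leibniz rule with the sign $(-1)^i$. A double form of type $(n,n)$ is identified with an $n$-form by means of $v_1\wedge\dots\wedge v_n$, and with a function by means of the volume form of $g_t$.

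Omitting wedge signs, put
\begin{gather*}
\gs=e^a\otimes v_a,\qquad\rs=R_{ab}\,e^a\otimes v_b,\qquad\ms=M_{ab}\,e^a\otimes v_b,\\
\Rs=\tfrac14R_{abcd}\,e^ae^b\otimes v_cv_d,\qquad\ps=\tfrac12P_{abc}\,e^ae^b\otimes v_c,\qquad\ps^*=\tfrac12P_{abc}\,e^c\otimes v_av_b .
\end{gather*}
Then $d^\nabla\gs=0$, $d^\nabla\Rs=0$ and $d^\nabla\rs=\ps$. The tensor $I$ corresponds to $\gs^2/2$.

\begin{lem}\label{evolution}
Along the flow $\dot\omega_{ab}=P_{abc}\,e^c$, and
$$\dot\gs=-\rs,\qquad\dot\Rs=d^\nabla\ps^*,\qquad\dot\rs=\ms-\frac{\rs}{2t}+\tfrac12\,d^\nabla({\rm grad}\,\scal).$$
\end{lem}

\begin{proof}
We have $\dot e^a=-R_{ab}e^b$, which is the formula for $\dot\gs$. Differentiating $de^a+\omega_{ab}\wedge e^b=0$ in time gives
$$\dot\omega_{ab}\wedge e^b=\tfrac12P_{bca}\,e^b\wedge e^c .$$
This has exactly one antisymmetric solution $\dot\omega$. Since $P_{abc}+P_{bca}+P_{cab}=0$, the solution is $P_{abc}e^c$.

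The curvature forms of $\nabla$ are $\Omega_{ab}=\frac12R_{abcd}\,e^ce^d$, and $\Rs=\frac12\Omega_{ab}\otimes v_av_b$. So the formula for $\dot\Rs$ is the general identity $\dot\Omega=d^\nabla\dot\omega$.

Finally, $D_tR_{ab}=\Delta R_{ab}+2R_{acbd}R_{cd}$. The components of $\dot\rs$ are $D_tR_{ab}-R_{ac}R_{bc}$, and the last formula follows from the definition of $M$.
\end{proof}

Now define
\begin{equation}\label{chi}
\Ss=\Rs+\tfrac\kappa2\,\gs^2,\qquad\chi=\Ss^p\,(\ms+\kappa t^{-5/4}\gs)+p\,\Ss^{p-1}\ps\,\ps^* .
\end{equation}
Regard $Q+2Q_0$ as a curvature tensor in dimension $n+1$. Then $\chi$ is its Euler integrand, up to a constant factor.

\subsection{The Euler form dominates the Pontryagin forms}

The connections $\nabla$ on $V$ combine to a connection over $[0,\tau]\times X$ with curvature $\wt\Omega=\Omega+dt\wedge\dot\omega$.

\begin{prop}\label{pointwise}
We have $\chi\ge0$. For every polynomial $\Phi$ of degree $4k$ in the Pontryagin forms,
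$$|\Phi(\wt\Omega)|\ \le\ C\,\chi^{1/2}\,(1+|R|)^k\ dt\,d\vol_{g_t}.$$
\end{prop}

\begin{proof}
We work at one point. By \eqref{QE}, both $Q+Q_0$ and $Q_0$ are sums of squares. Hence there are 2-forms $B^\nu$, 1-forms $A^\nu$ and signs $\epsilon_\nu$ such that
$$Q=\sum_\nu\epsilon_\nu\,(B^\nu_{ab}U_{ab}+A^\nu_aW_a)^2,\qquad Q+2Q_0=\sum_\nu(B^\nu_{ab}U_{ab}+A^\nu_aW_a)^2 .$$
Put $\xi^\nu=B^\nu+dt\wedge A^\nu$, where $B^\nu=\frac12B^\nu_{ab}\,e^ae^b$. Define numbers $x_{\nu_0\dots\nu_p}$ by
$$\xi^{\nu_0}\wedge\dots\wedge\xi^{\nu_p}=x_{\nu_0\dots\nu_p}\ dt\wedge d\vol_{g_t}.$$
Thus $x_{\nu_0\dots\nu_p}$ is a sum of $p+1$ terms, in each of which one factor is an $A$ and the others are $B$'s.

The expansion of $Q+2Q_0$ says that
\begin{gather*}
\Ss=\sum B^\nu\otimes B^\nu,\qquad\ms+\kappa t^{-5/4}\gs=\sum A^\nu\otimes A^\nu,\\
\ps=\sum B^\nu\otimes A^\nu,\qquad\ps^*=\sum A^\nu\otimes B^\nu .
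\end{gather*}
Square $x_{\nu_0\dots\nu_p}$ and sum over all indices. Each of the $p+1$ diagonal terms gives $\Ss^p(\ms+\kappa t^{-5/4}\gs)$. Each of the $p(p+1)$ cross terms gives $\Ss^{p-1}\ps\,\ps^*$. Therefore
\begin{equation}\label{squares}
\sum x_{\nu_0\dots\nu_p}^2=(p+1)\,\chi .
\end{equation}

By Lemma~\ref{evolution}, the expansion of $Q$ says that $\wt\Omega_{ab}=\sum_\nu\epsilon_\nu B^\nu_{ab}\,\xi^\nu$. Since $p+1=2k$, it follows that
$$\Phi(\wt\Omega)=\sum\epsilon_{\nu_0}\cdots\epsilon_{\nu_p}\ \Phi(B^{\nu_0},\dots,B^{\nu_p})\ x_{\nu_0\dots\nu_p}\ dt\wedge d\vol_{g_t}.$$
By the Cauchy--Schwarz inequality and \eqref{squares}, the coefficient is at most $C\chi^{1/2}(\sum_\nu|B^\nu|^2)^k$ in absolute value. Finally, $\sum_\nu|B^\nu|^2=\scal+n(n-1)\kappa$.
\end{proof}

\subsection{The Euler form is a time derivative}

\begin{prop}\label{monotone}
Let $F(t)=\int_X\Ss^p\,\rs$. Then
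\begin{equation}\label{derivative}
\frac1{\sqrt t}\,\frac d{dt}\big(\sqrt t\,F\big)=\int_X\chi\ -\ \kappa\,t^{-5/4}\int_X\Ss^p\gs\ -\ p\,\kappa\int_X\Ss^{p-1}\gs\,\rs^2 .
\end{equation}
Consequently
\begin{equation}\label{total}
\int_0^\tau\sqrt t\int_X\chi\ dt\ \le\ C\,\vol(X).
\end{equation}
\end{prop}

\begin{proof}
We have $d^\nabla\Ss=0$, and $\dot\Ss=d^\nabla\ps^*-\kappa\,\gs\rs$ by Lemma~\ref{evolution}. The term $\Ss^p\,d^\nabla({\rm grad}\,\scal)$ is exact, so
$$\dot F=p\int_X\Ss^{p-1}(d^\nabla\ps^*)\,\rs\ -\ p\,\kappa\int_X\Ss^{p-1}\gs\,\rs^2\ +\int_X\Ss^p\ms\ -\ \frac F{2t}.$$
Now $d^\nabla(\ps^*\rs)=(d^\nabla\ps^*)\rs-\ps^*\ps$ and $\ps^*\ps=\ps\,\ps^*$. So the first term equals $p\int_X\Ss^{p-1}\ps\,\ps^*$. Comparing with \eqref{chi} gives \eqref{derivative}.

If $\kappa=0$, the last two terms of \eqref{derivative} vanish. Otherwise $p=1$, and by \eqref{flow} and \eqref{petrunin} they are bounded in absolute value by
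$$Ct^{-5/4}\int_X(1+|R|)+C\int_X|R|^2\ \le\ Ct^{-5/4}\,\vol(X).$$
This is integrable against $\sqrt t\,dt$. Also $\sqrt t\,F\to0$ as $t\to0$, and $|F(\tau)|\le C\,\vol(X)$ by \eqref{flow}. Multiplying \eqref{derivative} by $\sqrt t$ and integrating gives \eqref{total}.
\end{proof}

For example, let $n=3$ and $\sec\ge0$, and let $K_1,K_2,K_3$ be the eigenvalues of the curvature operator. Then \eqref{derivative} says that $\sqrt t\int_X(K_1K_2+K_2K_3+K_3K_1)$ is non-decreasing along the Ricci flow.

\subsection{Proof of Theorem~\ref{upper}}

Let $\Phi$ be $L_k$ or $\wh A_k$. Then $T_\Phi(g,g_\tau;1)$ is the integral of $\Phi(\wt\Omega)$ over $[0,\tau]\times X$. Proposition~\ref{pointwise} and the Cauchy--Schwarz inequality give
$$|T_\Phi(g,g_\tau;1)|^2\ \le\ C\left(\int_0^\tau\sqrt t\int_X\chi\ dt\right)\left(\int_0^\tau\frac1{\sqrt t}\int_X(1+|R|)^{2k}\ dt\right).$$
The first factor is bounded by \eqref{total}. By \eqref{doubling} and \eqref{petrunin}, the second is at most
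$$C\,\vol(X)\int_0^\infty t^{-1/2}\min(\Lambda,t^{-1})^{2k-1}\,dt\ \le\ C\,\Lambda^{2k-\frac32}\,\vol(X).$$
Since $k-\frac34=\frac{n-2}4$, we conclude that
\begin{equation}\label{T bound}
|T_\Phi(g,g_\tau;1)|\le C\,\Lambda^{\frac{n-2}4}\,\vol(X).
\end{equation}
The bound for $\es$ now follows from \eqref{aps sig}, \eqref{T bound} and \eqref{bounded geometry}.

\subsubsection{The Dirac operator}

Here we must also bound the integer in \eqref{aps dir}. Let $D$ be the Dirac operator of $g_t$, transferred unitarily to a fixed Hilbert space as in \cite{BG}. Put
$$\eta_0(t)=\frac1{\sqrt\pi}\int_0^1\sigma^{-1/2}\,\Tr(De^{-\sigma D^2})\,d\sigma .$$
This is smooth in $t$ \cite{BF}. The difference $\ed(g_t)-\eta_0(t)$ is the sum of ${\rm sign}(\lambda)\,{\rm erfc}|\lambda|$ over the non-zero eigenvalues $\lambda$ of $D$. Its absolute value is at most $\Tr e^{-D^2}$. Modulo $\Z$ it is smooth in $t$, with derivative $-\frac2{\sqrt\pi}\Tr(\dot De^{-D^2})$. Hence \eqref{aps dir} gives
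\begin{equation}\label{eta0}
\eta_0(\tau)-\eta_0(0)=2\,T_{\wh A_k}(g,g_\tau;1)+\frac2{\sqrt\pi}\int_0^\tau\Tr(\dot De^{-D^2})\,dt .
\end{equation}

Let $\psi_i$ be an orthonormal basis of eigenspinors, with eigenvalues $\lambda_i$. By the Lichnerowicz formula, Kato's inequality and $\scal\ge-C$, the kernel of $e^{-D^2/2}$ is dominated by a constant times the scalar heat kernel. The latter is bounded by \eqref{flow} and the Li--Yau estimate \cite{LY}. Thus, for $0\le t\le\tau$,
\begin{equation}\label{spinors}
\sum_ie^{-\lambda_i^2/2}|\psi_i(x)|^2\le C,\qquad\|\nabla\psi_i\|_{L^2}^2\le\lambda_i^2+C .
\end{equation}
In particular $|\ed(g_t)-\eta_0(t)|\le C\,\vol(X)$.

The variation formula of \cite{BG} reads
$$\langle\dot D\psi_i,\psi_i\rangle={\rm Re}\int_XR_{ab}\,\langle e^a\cdot\nabla_b\psi_i,\psi_i\rangle .$$
By the Cauchy--Schwarz inequality, \eqref{spinors}, \eqref{flow} and \eqref{petrunin},
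\begin{align*}
|\Tr(\dot De^{-D^2})|&\le C\int_X|R|\,\Big(\sum_ie^{-\lambda_i^2}|\psi_i|^2\Big)^{1/2}\Big(\sum_ie^{-\lambda_i^2}|\nabla\psi_i|^2\Big)^{1/2}\\
&\le C\,\|R\|_{L^2}\,\vol(X)^{1/2}\ \le\ Ct^{-1/2}\,\vol(X).
\end{align*}
So the last term of \eqref{eta0} is at most $C\,\vol(X)$ in absolute value. The bound for $\ed$ follows from \eqref{T bound} and \eqref{bounded geometry}. \hfill$\Box$

\appendix
\bigskip
\noindent{\Large\bf Appendix}

\section{Estimates for the Ricci Flow}

We state the published estimates used in \S\S\ref{sec harnack}--\ref{euler}. Let $(X^n,g)$ be closed, with $R(g)\ge-I_g$ and with unit balls of volume at least $v$. Constants depend only on $n$, $v$ and the order of differentiation.

\subsection{Existence and curvature bounds}

By \cite[Theorem 1]{BCW} and the persistence of lower volume bounds \cite[\S6]{Si}, there is $\tau=\tau(n,v)\in(0,1]$ such that the Ricci flow from $g$ exists on $[0,\tau]$ and satisfies
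\begin{equation}\label{flow}
R(g_t)\ge-CI,\qquad|R(g_t)|\le C/t,\qquad\vol_{g_t}B_{g_t}(x,r)\ge r^n/C\quad(0<r\le1).
\end{equation}
In particular $\vol_{g_t}(X)\le C\,\vol_g(X)$. Shi's estimates \cite{Sh} then give
\begin{equation}\label{shi}
|\nabla^iR(g_t)|\le C_i\,t^{-1-i/2}.
\end{equation}

Suppose also that $\sec(g)\le\Lambda$, with $\Lambda\ge1$. The maximum principle for $(\pd_t-\Delta)|R|^2\le C|R|^3$ gives $|R|\le C\Lambda$ up to a time $c/\Lambda$. Combined with \eqref{flow}, this gives
\begin{equation}\label{doubling}
1+|R(g_t)|\le C\min(\Lambda,t^{-1}).
\end{equation}

\subsection{The heat kernel}

Let $G(x,t;y)$ be the fundamental solution of $\pd_t-\Delta-\scal$ which starts at the point $y$ at time zero. By \cite[Proposition 3.1]{BCW}, the last two bounds in \eqref{flow} imply
\begin{equation}\label{kernel}
G(x,t;y)\le Ct^{-n/2}\exp\big(-d_g(x,y)^2/Ct\big).
\end{equation}

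\subsection{The curvature integral}

Petrunin's theorem \cite{Pe} states that $\int_{B(x,1)}\scal\le C(n)$ on any complete $n$-manifold with $\sec\ge-1$. By \eqref{flow}, a fixed multiple of $g_t$ has $\sec\ge-1$ and is covered by $C\,\vol_g(X)$ unit balls. Also $|R|\le C(\scal+C')$. Hence
\begin{equation}\label{petrunin}
\int_X(1+|R(g_t)|)\,d\vol_{g_t}\le C\,\vol_g(X).
\end{equation}

\subsection{The $\eta$-invariant at time $\tau$}

By \eqref{flow} and \eqref{shi}, the curvature of $g_\tau$ and all its derivatives are bounded, and the injectivity radius of $g_\tau$ is bounded below. Under these conditions the $\eta$-invariants are bounded by a constant times the volume \cite{CG,Ra}. Thus
\begin{equation}\label{bounded geometry}
|\es(g_\tau)|\le C\,\vol_g(X),\qquad|\ed(g_\tau)|\le C\,\vol_g(X).
\end{equation}

\begin{thebibliography}{99}

\bibitem{APS} Atiyah, M.F., Patodi, V.K., Singer, I.M.: 1975, `Spectral asymmetry and Riemannian geometry' I and II, Math. Proc. Camb. Phil. Soc. {\bf 77}, 43--69, and {\bf 78}, 405--432.

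\bibitem{BCW} Bamler, R., Cabezas-Rivas, E., Wilking, B.: 2019, `The Ricci flow under almost non-negative curvature conditions', Invent. Math. {\bf 217}, 95--126.

\bibitem{BCT} Bennett, J., Carbery, A., Tao, T.: 2006, `On the multilinear restriction and Kakeya conjectures', Acta Math. {\bf 196}, 261--302.

\bibitem{BC} Bismut, J-M., Cheeger, J.: 1989, `$\eta$-invariants and their adiabatic limits', J. Amer. Math. Soc. {\bf 2}, 33--70.

\bibitem{BF} Bismut, J-M., Freed, D.S.: 1986, `The analysis of elliptic families' I and II, Comm. Math. Phys. {\bf 106}, 159--176, and {\bf 107}, 103--163.

\bibitem{BG} Bourguignon, J-P., Gauduchon, P.: 1992, `Spineurs, op\'erateurs de Dirac et variations de m\'etriques', Comm. Math. Phys. {\bf 144}, 581--599.

\bibitem{CG} Cheeger, J., Gromov, M.: 1985, `Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds', J. Diff. Geom. {\bf 21}, 1--34.

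\bibitem{CC} Chow, B., Chu, S-C.: 1995, `A geometric interpretation of Hamilton's Harnack inequality for the Ricci flow', Math. Res. Lett. {\bf 2}, 701--718.

\bibitem{Do} Dodziuk, J.: 1982, `Eigenvalues of the Laplacian on forms', Proc. Amer. Math. Soc. {\bf 85}, 437--443.

\bibitem{GIJP} Guralnik, G., Iorio, A., Jackiw, R., Pi, S-Y.: 2003, `Dimensionally reduced gravitational Chern--Simons term and its kink', Ann. Physics {\bf 308}, 222--236.

\bibitem{Ha} Hamilton, R.S.: 1993, `The Harnack estimate for the Ricci flow', J. Diff. Geom. {\bf 37}, 225--243.

\bibitem{Ku} Kulkarni, R.S.: 1972, `On the Bianchi identities', Math. Ann. {\bf 199}, 175--204.

\bibitem{LP} Lebedeva, N., Petrunin, A.: 2024, `Curvature tensor of smoothable Alexandrov spaces', Geom. Topol. {\bf 28}, 3869--3907.

\bibitem{LY} Li, P., Yau, S-T.: 1986, `On the parabolic kernel of the Schr\"odinger operator', Acta Math. {\bf 156}, 153--201.

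\bibitem{Ne} Nelson, C.: 2026, `The adiabatic b-calculus and the global anomaly formula on manifolds with boundary', arXiv:2610.16938.

\bibitem{Pe} Petrunin, A.: 2009, `An upper bound for the curvature integral', St. Petersburg Math. J. {\bf 20}, 255--265.

\bibitem{Qu} Quillen, D.G.: 1985, `Determinants of Cauchy--Riemann operators over a Riemann surface', Funct. Anal. Appl. {\bf 19}, 31--34.

\bibitem{Ra} Ramachandran, M.: 1993, `Von Neumann index theorems for manifolds with boundary', J. Diff. Geom. {\bf 38}, 315--349.

\bibitem{Sc} Scott, S.: 2007, `$\eta$ forms and determinant lines', arXiv preprint.

\bibitem{Sh} Shi, W-X.: 1989, `Deforming the metric on complete Riemannian manifolds', J. Diff. Geom. {\bf 30}, 223--301.

\bibitem{Si} Simon, M.: 2012, `Ricci flow of non-collapsed three manifolds whose Ricci curvature is bounded from below', J. Reine Angew. Math. {\bf 662}, 59--94.

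\end{thebibliography}
\end{document}
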